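\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\GNZ}{\mathrm{GL}(N,\Z)}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title[A short proof of global rigidity on tori]{A short proof of global rigidity for abelian Anosov actions on tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the global rigidity theorem of Rodriguez Hertz for
abelian actions by toral automorphisms, based on averaging and interpolation.
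It applies to every $C^r$ Anosov action on $\T^N$, $r>1$, whose linear part
has no rank one factors.
\end{abstract}

\maketitle

\section{Introduction}

Consider an action $\rho$ of $\Z^k$ by diffeomorphisms of $\T^N=\R^N/\Z^N$,
and let $\rho_*:\Z^k\to\GNZ$ be the induced action in homology. One calls
$\rho$ an Anosov action when some $\rho(n_0)$ is an Anosov diffeomorphism.
The Franks--Manning conjugacy $h$ of this element then carries $\rho$ to an
affine action with linear part $\rho_*$, and global rigidity is the statement
that $h$ is a diffeomorphism. Rodriguez Hertz \cite[Theorem 2.1]{RH} proved
this for $C^2$ actions under four hypotheses on $\rho_*$: simplicity of the
spectrum, density of the eigenvalues, separation of the stable exponents, and
bunching. The purpose of this note is to give a short proof of his theorem.
Only the second hypothesis will be needed.

\begin{theorem}\label{dense}
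Assume that on each common eigenspace of $\rho_*$ the eigenvalues are dense in
$\R^+$ or in $\C$, according to whether they are real or complex. Let $\rho$
be a $C^r$ Anosov action, $1<r\leq\infty$, inducing $\rho_*$. Then $h$ is a
$C^s$ diffeomorphism for every $1<s<r$. In particular, it is $C^\infty$ if
$\rho$ is.
\end{theorem}

We deduce this from Theorem~\ref{main}, in which density is weakened to the
absence of rank one factors. The results we quote are the classical
properties of $h$, the stable manifold theorem, and the interpolation
inequality for H\"older norms.

Local rigidity of such actions was established by Katok and Lewis \cite{KL}
and by Katok and Spatzier \cite{KS}. For the global theorem we know of two
earlier proofs. The one in \cite{RH} linearizes the action at periodic points
by extending a theorem of Hartman, and classifies H\"older conjugacies between
linear actions. It then uses absolute continuity, Pesin theory and bunching to
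make the invariant foliations smooth.

The second proof covers all $C^\infty$ Anosov actions without rank one
factors, also on nilmanifolds; see \cite{Sp} for a recent account. Fisher,
Kalinin and Spatzier \cite{FKS} treat actions with an Anosov element in every
Weyl chamber. They use a smooth invariant measure, exponential mixing, and a
regularity theorem for distributions along foliations. Rodriguez Hertz and
Wang \cite{RHW} produce these Anosov elements, by a further regularity
theorem, Pesin and Ledrappier--Young theory, and Ma\~n\'e's quasi-Anosov
criterion.

Our argument needs none of these tools. Let $G$ be a lift of $h^{-1}$. Since
$G-\id$ is periodic, the mean of $G(y+v)-G(y)$ over $y\in\T^N$ is $v$. Take an
element of the action that contracts the stable leaves, but whose linear part
is almost isometric on one coarse Lyapunov space. The iterates of a stable
plaque are bounded in $C^r$. Moving the plaque by an exponentially small
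amount, we can make its $j$-th iterate land exponentially close to any
prescribed point. Averaging over that point cancels the nonlinear part of $G$,
and gives very good smooth approximations to one component of $h$ on the
original plaque. So this component is smooth along the leaves. The same
perturbation shows that if it had one critical point, then every point would
be critical.

Several ideas are borrowed. Playing an element near a Weyl chamber wall
against an exponential rate of equidistribution is the idea of \cite{FKS},
and recurrence along a wall is already central in \cite{KS}. The plan of
proving that one component of $h$ is a smooth submersion on the stable leaves,
and then passing to its level sets, is that of \cite{RHW}. That a H\"older
conjugacy forces uniform contraction is shown in \cite{RH} and \cite{FKS} by
Pesin theory. Averages over nearby plaques occur, in a rank one problem, in
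\cite{ZW}. What we believe to be new are the proofs of
Lemma~\ref{contraction} and of Propositions~\ref{smooth}
and~\ref{submersion}, and the induction that replaces the construction of
Anosov elements.

Section~\ref{basics} fixes the notation and states the main theorem.
Sections~\ref{approx}, \ref{wall} and~\ref{plaques} contain preliminary lemmas
on functions, on the linear action and on plaques. The heart of the proof is
Section~\ref{leaves}, which may be read first, and Section~\ref{end}
concludes.

\section{Definitions and main theorem}\label{basics}

\subsection{Definitions}
Positive constants $C,c$ change from line to line. They may depend on data
already fixed, such as an element $m\in\Z^k$, but never on points or on the
number $j$ of iterates.

\subsubsection{Conjugacies}
Let $f=\rho(n_0)$ be Anosov. By \cite{Fr,Ma}, the matrix $\rho_*(n_0)$ is
hyperbolic, and there is a homeomorphism $h$ homotopic to the identity with
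$h\circ f=\rho_*(n_0)\circ h$. Both $h$ and $h^{-1}$ are H\"older
\cite[Theorem 19.1.2]{KH}, say with exponent $\beta\in(0,1)$. A homeomorphism
commuting with a hyperbolic toral automorphism is affine \cite{Wa}. Hence each
$h\rho(n)h^{-1}$ is affine, with linear part $\rho_*(n)$.

Let $H:\R^N\to\R^N$ be a lift of $h$, and put
$$
G=H^{-1},\qquad \Delta(y,v)=G(y+v)-G(y).
$$
Since $G-\id$ is $\Z^N$-periodic, $\Delta$ is periodic in $y$, locally
$\beta$-H\"older in $(y,v)$, and
\begin{equation}\label{mean}
\int_{\T^N}\Delta(y,v)\,dy=v .
\end{equation}
Whenever $m\in\Z^k$ has been chosen, $F$ denotes a lift of $\rho(m)$ and
$A=\rho_*(m)$. The map $HF^jG$ is $A^j$ followed by a translation, so
\begin{equation}\label{conj}
F^jx'-F^jx=\Delta\bigl(HF^jx,\;A^j(Hx'-Hx)\bigr).
\end{equation}

\begin{remark}
The conclusion of \cite{RH} is worded as a conjugacy to $\rho_*$ itself, and
what is proved there is that $h$ is a diffeomorphism. The first statement
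follows from the second when $\rho$ has a fixed point, by composing $h$ with a
translation. This is always so on a finite index subgroup. In general the
affine model is unavoidable \cite{Hu}. For example, let $A_1,A_2$ be commuting
hyperbolic matrices congruent to the identity modulo $2$. The maps
$z\mapsto A_1z$ and $z\mapsto A_2z+(A_1-\id)^{-1}e_1$ commute on $\T^N$, and a
common fixed point would force $e_1\in2\Z^N$.
\end{remark}

\subsubsection{Lyapunov exponents}
There is a $\rho_*$-invariant splitting $\R^N=\bigoplus E_\chi$, indexed by
linear functionals $\chi$ on $\R^k$, such that the eigenvalues of
$\rho_*(n)|E_\chi$ have modulus $e^{\chi(n)}$. These functionals are the
\emph{Lyapunov exponents}, and none vanishes at $n_0$. Grouping positively
proportional exponents gives the \emph{coarse Lyapunov splitting}
$\R^N=\bigoplus E^i$, with projections $\pi_i$. The index $i$ is \emph{stable}
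if the exponents on $E^i$ are negative at $n_0$. They are then positive
multiples of a functional $\chi_i$ with $\chi_i(n_0)=-1$.

The letter $I$ will denote a nonempty set of stable indices. We put
$$
E^I=\bigoplus_{i\in I}E^i,\qquad
\cC_I=\{a\in\R^k:\chi_i(a)<0\text{ for all }i\in I\}.
$$
Thus $\cC_I$ is an open convex cone containing $n_0$. Call $i\in I$
\emph{extreme} if some $a\in\R^k$ has $\chi_i(a)=0$ and $\chi_l(a)<0$ for all
other $l\in I$. Every vertex $\chi_i$ of the convex hull of
$\{\chi_l:l\in I\}$ gives an extreme index. Indeed, there is $b$ with
$\chi_i(b)>\chi_l(b)$ for $l\neq i$, and we may take $a=b+\chi_i(b)n_0$. So
$I$ has an extreme index, and it has at least two if $|I|\geq2$.

\subsection{Main theorem}
A \emph{factor} of $\rho_*$ is the action induced on $\R^N/S$, where
$S\neq\R^N$ is an invariant rational subspace. We shall assume:
\begin{enumerate}
\item[$(*)$] every factor of $\rho_*$ has two linearly independent Lyapunov
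exponents.
\end{enumerate}

\begin{theorem}\label{main}
Let $\rho$ be a $C^r$ Anosov action of $\Z^k$ on $\T^N$, $1<r\leq\infty$, such
that $\rho_*$ satisfies $(*)$. Then $h$ is a $C^s$ diffeomorphism for every
$1<s<r$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{dense} from Theorem~\ref{main}]
Suppose that all exponents of some factor are multiples of one of them,
$\chi$. By density, $\chi(\Z^k)\cap[0,1]$ is infinite. The elements $n$ with
$\chi(n)\in[0,1]$ act on the factor with bounded eigenvalues and integral
characteristic polynomials. So only finitely many polynomials occur, and hence
only finitely many values $e^{\chi(n)}$. This contradiction proves $(*)$.
\end{proof}

Condition $(*)$ is a form of the usual absence of rank one factors. If it
fails, it fails on an irreducible factor, where by Dirichlet's unit theorem
the acting matrices form a virtually cyclic group. For $r=\infty$,
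Theorem~\ref{main} is therefore the toral case of the theorem of \cite{RHW}.

As the conclusion concerns only $s<r$, we may lower $r$ at will. From now on
$r$ and $s$ denote finite non-integer numbers greater than $1$, and $\rho$ is
at least $C^r$.

\section{Smoothness by approximation}\label{approx}

The two lemmas of this section are classical and go back to Bernstein. Write
$\|\cdot\|_t$ for the $C^t$ norm. For maps defined on a ball or on a Euclidean
space, the interpolation inequality \cite[Theorem A.5]{Ho} states that
\begin{equation}\label{interp}
\|u\|_t\leq C\|u\|_0^{1-t/r}\|u\|_r^{t/r},\qquad 0<t<r .
\end{equation}

\begin{lemma}\label{bernstein}
Let $0<\delta<1$ and $\mu,\nu>0$. Suppose that
$\|u_j-u\|_0\leq K\delta^{\mu j}$ and $\|u_j\|_r\leq K\delta^{-\nu j}$ for all
$j\geq j_0$. Then $\|u\|_s\leq CK$ whenever $s<r\mu/(\mu+\nu)$.
\end{lemma}

\begin{proof}
By \eqref{interp}, $\|u_{j+1}-u_j\|_s\leq CK\delta^{(\mu-(\mu+\nu)s/r)j}$,
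which is summable.
\end{proof}

The next lemma is the easy, flat case of Journ\'e's lemma \cite{J}.

\begin{lemma}\label{flat}
Let $u$ be a continuous map on a Euclidean space $V=V_1+V_2$. If its
restrictions to all translates of the subspaces $V_1$ and $V_2$ have $C^r$
norm at most $K$, then $\|u\|_s\leq CK$ for every $s<r$.
\end{lemma}

\begin{proof}
Shrinking $V_2$, assume that the sum is direct. Take smooth compactly
supported functions $\kappa_l$ on $V_l$, with integral one and with vanishing
moments of orders $1,\dots,[r]$. Put
$$
u_j(z)=\iint u\bigl(z+2^{-j}(v_1+v_2)\bigr)\kappa_1(v_1)\kappa_2(v_2)\,dv_1\,dv_2 .
$$
Taylor's formula, first in $v_1$ and then in $v_2$, gives
$\|u_j-u\|_0\leq CK2^{-rj}$. Differentiating the kernel gives
$\|u_j\|_R\leq CK2^{Rj}$ for every $R$. Now Lemma~\ref{bernstein} applies for
$s<Rr/(R+r)$, and $R$ is arbitrarily large.
\end{proof}

\section{Linear elements near a wall}\label{wall}

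This section concerns only $\rho_*$, and it is the one place where $(*)$ is
used. The Diophantine estimate in the proof is Katznelson's \cite{Kz}.

\begin{lemma}\label{element}
Let $i$ be extreme in $I$ and let $\epsilon>0$. There are
$m\in\cC_I\cap\Z^k$ and $\delta\in(0,1)$ such that, for all $j\geq0$,
\begin{enumerate}[a)]
\item $\|A^{-j}|E^i\|\leq C\delta^{-\epsilon j}$;
\item the graph $\{(z,A^jz):z\in\T^N\}$ is $C\delta^j$-dense in
$\T^N\times\T^N$.
\end{enumerate}
\end{lemma}

\begin{proof}
The points $a$ in the definition of an extreme index form an open subset of
$\ker\chi_i$. Choose one at which no exponent vanishes except the multiples of
$\chi_i$. Let $E^+$ be the sum of the $E_\chi$ with $\chi(a)>0$, and rescale
$a$ so that $\chi(a)>1$ for these $\chi$.

No nonzero integral linear form $\eta$ vanishes on $E^+$. Otherwise the common
kernel $S$ of such forms defines a factor whose exponents are all nonpositive
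at $a$. Counted with multiplicity they add up to zero, since determinants are
$\pm1$. So they all vanish at $a$ and are multiples of $\chi_i$, contrary to
$(*)$.

The complexification of $E^+$ is a sum of common generalized eigenspaces of
integer matrices. It therefore has a basis whose coordinates are algebraic
integers in a number field, of degree $d$ say. For $\eta\neq0$, some basis
vector $v$ has $\eta(v)\neq0$. The product of the conjugates of $\eta(v)$ is a
nonzero integer, and each conjugate is $O(|\eta|)$. Hence
\begin{equation}\label{liouville}
\|\eta|E^+\|\geq c|\eta|^{-d}.
\end{equation}

Put $M=(d+1)(2N+1)$. As $a$ lies in the closure of $\cC_I$, there is a
rational point $m/p\in\cC_I$, with $m\in\Z^k$ and $p$ a positive integer, at
which the exponents on $E^+$ exceed $1$ and those on $E^i$ exceed
$-\epsilon/M$. Then a) holds with $\delta=e^{-p/M}$. Also
$\|A^{-j}|E^+\|\leq Ce^{-pj}$, so \eqref{liouville} gives
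$|\eta\circ A^j|\geq ce^{pj}|\eta|^{-d}$.

The graph in b) is a subtorus $X$, and the characters trivial on $X$ are the
pairs $\zeta=(-\eta\circ A^j,\eta)$. By the last inequality, the nonzero ones
have $|\zeta|\geq R:=ce^{pj/(d+1)}$. Suppose that $X$ misses a ball of radius
$t\leq1/4$. A standard bump function $\phi$ of integral one supported in this
ball has $|\hat\phi(\zeta)|\leq C(t|\zeta|)^{-2N-1}$. Integrating its Fourier
series over $X$ gives
$$
0=\int_X\phi\geq1-Ct^{-2N-1}\sum_{|\zeta|\geq R}|\zeta|^{-2N-1}
\geq1-Ct^{-2N-1}R^{-1}.
$$
Thus $t\leq CR^{-1/(2N+1)}\leq C\delta^j$, which proves b).
\end{proof}

Since $HF^jG$ is $A^j$ followed by a translation and $G$ is H\"older, b) has
the following consequence. For all $x,y\in\R^N$ and $j\geq0$ there is $x'$
such that
\begin{equation}\label{target}
|x'-x|\leq C\delta^{\beta j},\qquad
\operatorname{dist}(HF^jx',\,y+\Z^N)\leq C\delta^j .
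\end{equation}

\section{Iterates of plaques}\label{plaques}

The sets $W^I(x)=G(Hx+E^I)$ form a topological foliation of $\R^N$, invariant
under $\Z^N$ and under the lifts of every $\rho(n)$. We say that $I$ is
\emph{$r$-regular} if these leaves are uniformly $C^r$. This means that the
tangent spaces $T_x=T_xW^I(x)$ exist and vary continuously, and that near $x$
the leaf $W^I(x)$ is a graph over a ball in $T_x$, with radius bounded below
and $C^r$ norm bounded above independently of $x$. If $I$ consists of all
stable indices, then $W^I$ is the lifted stable foliation of $f$, and $I$ is
$r$-regular by the stable manifold theorem \cite{HPS}.

Let $I$ be $r$-regular. For some $\epsilon_0>0$ and all
$|x'-x|\leq\epsilon_0$, the leaf through $x'$ is parametrized near $x'$ by
$$
\sigma_{x,x'}(t)=x'+t+\gamma(t),\qquad t\in T_x,\quad |t|\leq\epsilon_0,
$$
where $\gamma(t)\perp T_x$, $\gamma(0)=0$, $\|D\gamma\|_0\leq1$ and
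$\|\gamma\|_r\leq C$. We restrict $|t|$ and $|x'-x|$ to be at most a much
smaller constant $\epsilon_1$, and call the resulting maps \emph{plaques}. The
conjugacy on a plaque is
$$
\psi_{x,x'}=H\circ\sigma_{x,x'}-Hx',
$$
and it takes values in $E^I$. We abbreviate $\sigma_x=\sigma_{x,x}$ and
$\psi_x=\psi_{x,x}$. Plaques depend H\"older continuously on the point:
\begin{equation}\label{holder}
\|\sigma_{x,x'}-\sigma_x\|_0+\|\psi_{x,x'}-\psi_x\|_0\leq C|x'-x|^{\beta^3}.
\end{equation}
Indeed, the point $G(Hx'+\psi_x(t))$ is within $C|x'-x|^{\beta^2}$ of
$\sigma_x(t)=G(Hx+\psi_x(t))$. As $\epsilon_1$ is small, it equals
$\sigma_{x,x'}(t')$ for some $|t'|\leq\epsilon_0$. Projecting to $T_x$ gives
$|t'-t|\leq C|x'-x|^{\beta^2}$. This bounds the first term, and applying $H$
bounds the second.

\begin{lemma}\label{contraction}
If $I$ is $r$-regular and $m\in\cC_I\cap\Z^k$, then
\begin{equation}\label{bounded}
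\|F^j\circ\sigma_{x,x'}-F^jx'\|_r\leq C\qquad\text{for all }j\geq0 .
\end{equation}
\end{lemma}

\begin{proof}
For $n\in\Z^k$ let
$$
\Lambda(n)=\lim_{j\to\infty}\frac1j\log\max_x\|D_x\rho(jn)|T_x\| .
$$
By commutativity $\Lambda$ is subadditive. It is also positively homogeneous,
and $|\Lambda(n)|\leq C|n|$. So it extends to a Lipschitz, positively
homogeneous function on $\R^k$. We have $\Lambda(n_0)<0$, because $W^I$ lies
in the stable foliation of $f$.

If $\Lambda(m)<0$, then \eqref{bounded} is the usual estimate for compositions
of contractions. Passing to a power of $F$, we may assume that
$\|DF|T_x\|\leq1/4$ for all $x$. Then $F$ sends plaques into plaques, and
$F^j\circ\sigma_{x,x'}=\sigma_{F^jx'}\circ g_j$. Here $g_{j+1}=\tau_j\circ g_j$
with $\|D\tau_j\|_0\leq1/2$ and $\|\tau_j\|_r\leq C$. By the chain rule,
$D^lg_{j+1}$ is $(D\tau_j\circ g_j)D^lg_j$ plus terms containing only lower
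derivatives of $g_j$. By induction on $l\leq[r]$ we obtain
$\|D^lg_{j+1}\|_0\leq\frac12\|D^lg_j\|_0+C$, and then the same recursion for
the H\"older seminorm of $D^{[r]}g_j$. So $\|g_j\|_r\leq C$.

It remains to see that $\Lambda<0$ on all of $\cC_I$. Let $\chi^+$ be the
maximum of the exponents on $E^I$. It is continuous and negative on $\cC_I$.
Suppose that $m\in\cC_I\cap\Z^k$ has $\Lambda(m)<0$. By \eqref{conj},
$$
\|F^j\circ\sigma_x-F^jx\|_0\leq C\|A^j|E^I\|^\beta .
$$
Interpolating with \eqref{bounded} gives $\|DF^j|T_x\|\leq C\|A^j|E^I\|^\kappa$,
where $\kappa=\beta(1-1/r)$ does not depend on $m$. Hence
$\Lambda(m)\leq\kappa\chi^+(m)$.

The open subset of $\cC_I$ where $\kappa\chi^+<\Lambda<0$ therefore has no
rational point, and is empty. So within $\cC_I$ the open set $\{\Lambda<0\}$
coincides with the closed set $\{\Lambda\leq\kappa\chi^+\}$. It contains
$n_0$, and $\cC_I$ is connected.
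\end{proof}

\section{Smoothness along leaves}\label{leaves}

Throughout this section $I$ is $r$-regular, $i$ is extreme in $I$, and
$1<s<r$.

\begin{proposition}\label{smooth}
The map $\pi_iH$ is uniformly $C^s$ along $W^I$, that is,
$\|\pi_i\psi_x\|_s\leq C$ for all $x$.
\end{proposition}

\begin{proof}
Put $\theta=\beta^5$. Choose $\epsilon>0$ with $s<r(1-\epsilon/\theta)$, and
take $m$ and $\delta$ from Lemma~\ref{element}. Fix $x$, and let $j\geq j_0$,
where $j_0$ is so large that \eqref{target} implies $|x'-x|\leq\epsilon_1$.

For each $y\in[0,1)^N$ let $x_y$ be a point $x'$ as in \eqref{target}. We may
take $y\mapsto x_y$ to be constant on the cubes of a grid of mesh at most
$\delta^j$. By \eqref{holder},
$\|\psi_{x,x_y}-\psi_x\|_0\leq C\delta^{\beta^4j}$, and $\|A^j|E^I\|\leq C$
because $m\in\cC_I$. So \eqref{conj} and the H\"older continuity of $\Delta$
give
\begin{align*}
F^j\sigma_{x,x_y}(t)-F^jx_y
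&=\Delta\bigl(HF^jx_y,\;A^j\psi_{x,x_y}(t)\bigr)\\
&=\Delta\bigl(y,\;A^j\psi_x(t)\bigr)+O(\delta^{\theta j}).
\end{align*}
Let $\Phi_j(t)$ be the average of the left side over $y$. By
Lemma~\ref{contraction} and by \eqref{mean},
$$
\|\Phi_j\|_r\leq C,\qquad \|\Phi_j-A^j\psi_x\|_0\leq C\delta^{\theta j}.
$$
By part a) of Lemma~\ref{element}, the maps $u_j=A^{-j}\pi_i\Phi_j$ then
satisfy
$$
\|u_j\|_r\leq C\delta^{-\epsilon j},\qquad
\|u_j-\pi_i\psi_x\|_0\leq C\delta^{(\theta-\epsilon)j}.
$$
Lemma~\ref{bernstein} finishes the proof.
\end{proof}

Let $L_x:T_x\to E^i$ be the derivative at $x$ of $\pi_iH$ restricted to
$W^I(x)$, and let
$$
q(x)=\min\bigl\{\|\ell\circ L_x\|:\ \ell\in(E^i)^*,\ |\ell|=1\bigr\}.
$$
This function is periodic, and it vanishes exactly where $L_x$ is not onto.

\begin{proposition}\label{submersion}
The function $q$ is bounded below by a positive constant.
\end{proposition}

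\begin{proof}
By Proposition~\ref{smooth}, the maps $\pi_i\psi_{x,x'}$ are bounded in $C^s$,
and so are the maps $\sigma_{x,x'}-x'$. Interpolating with \eqref{holder}, we
find that $D\sigma_{x,x'}(0)$ and $L_{x'}D\sigma_{x,x'}(0)$ differ from their
values at $x'=x$ by at most $C|x'-x|^\alpha$, where $\alpha=\beta^3(1-1/s)$.
Hence $q$ is $\alpha$-H\"older, and by periodicity it suffices to show that
$q$ has no zero.

Suppose that $q(x_0)=0$. Take $m$ and $\delta$ from Lemma~\ref{element} with
$\epsilon<\alpha\beta$. Given any $x$, \eqref{target} with $y=Hx_0$ provides
points $x_j\to x$ such that $F^jx_j$ is within $C\delta^{\beta j}$ of
$x_0+\Z^N$. Differentiating $\pi_iHF^j=A^j\pi_iH+\text{const}$ along the leaf
gives $L_{x_j}=A^{-j}L_{F^jx_j}DF^j|T_{x_j}$. By Lemma~\ref{contraction},
$$
q(x_j)\leq\|A^{-j}|E^i\|\;q(F^jx_j)\;\|DF^j|T_{x_j}\|
\leq C\delta^{(\alpha\beta-\epsilon)j}\longrightarrow0 .
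$$
So $q$ vanishes identically.

On the other hand, $H$ maps each leaf homeomorphically onto a translate of
$E^I$, so $\pi_iH$ is an open map from the leaf to $E^i$. Near a point of the
leaf where its rank is largest, the rank is constant. By the constant rank
theorem, openness forces this rank to be $\dim E^i$. Then $q>0$ at that point,
a contradiction.
\end{proof}

\begin{corollary}\label{descend}
If $|I|\geq2$, then $I\setminus\{i\}$ is $s$-regular.
\end{corollary}

\begin{proof}
The leaves of $W^{I\setminus\{i\}}$ are the level sets of $\pi_iH$ in the
leaves of $W^I$. By the two propositions and the implicit function theorem
they are uniformly $C^s$. Their tangent spaces $\ker L_x$ vary continuously.
\end{proof}

\section{Putting the pieces together}\label{end}

We first assemble the components along a single foliation.

\begin{proposition}\label{induction}
Let $I$ be $r$-regular and let $1<s<r$. Then the restrictions of $G-\id$ to
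the translates of $E^I$ are bounded in $C^s$, and the derivative of $G$ along
$E^I$ is everywhere injective.
\end{proposition}

\begin{proof}
We use induction on $|I|$, for all $r$ and $s$ at once. If $I=\{i\}$, then
$\psi_x=\pi_i\psi_x$. By Propositions~\ref{smooth} and~\ref{submersion}, this
map is bounded in $C^s$ and $D\psi_x(0)$ has a bounded inverse. Since
$G(Hx+v)=\sigma_x(\psi_x^{-1}(v))$ for small $v\in E^I$, the inverse function
theorem gives the claim.

If $|I|\geq2$, take two different extreme indices $i$ and $l$. By
Corollary~\ref{descend}, $I\setminus\{i\}$ and $I\setminus\{l\}$ are
$s'$-regular for every $s'<r$, so the claim holds for both sets and every
$s<r$. As $E^I=E^{I\setminus\{i\}}+E^{I\setminus\{l\}}$, Lemma~\ref{flat}
gives the $C^s$ bound along $E^I$. Now suppose that $DG(z)v=0$ with
$v\in E^I$. Differentiating $\pi_iH\circ G=\pi_i$ along $E^I$ gives
$\pi_iv=L_{Gz}DG(z)v=0$. So $v\in E^{I\setminus\{i\}}$, and $v=0$ by the
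induction hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Proposition~\ref{induction} to the set of all stable indices, and then
do the same with $-n_0$ in place of $n_0$. For every $s<r$, the map $G-\id$ is
uniformly $C^s$ along both the stable and the unstable space of
$\rho_*(n_0)$. By Lemma~\ref{flat}, $G$ is $C^s$ on $\R^N$ for every $s<r$.

The derivative of $G$ sends these two spaces injectively into the stable and
unstable bundles of $f$, which are complementary. So it is invertible
everywhere. Thus the homeomorphism $G$ is a $C^s$ diffeomorphism, and so is
$h$.
\end{proof}

The averaging rests on the identity \eqref{mean}, which uses the additive
structure of the torus. We make no claim about nilmanifolds, for which we
refer to \cite{RHW}.

\end{document}
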